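\documentclass[a4paper,12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\kl}{\mathrm{kl}}

\title{Optimal Hypothesis Selection in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Given $n$ hypotheses and samples from an unknown distribution, we learn the distribution in total variation with the optimal approximation factor $2$, the optimal number $O(\epsilon^{-2}\log(n/\delta))$ of samples, and $O(n)$ time per sample, on an arbitrary domain. When the output must be one of the hypotheses we attain the optimal factor $3$ with the same resources, and a lower bound shows that this running time is optimal for failure probability $\delta\le 1/n$.\footnote{The algorithms adapt the sampled primal-dual method that Garber and Hazan \cite{GH}, following Clarkson, Hazan and Woodruff \cite{CHW}, developed for semidefinite programming.}
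\end{abstract}

\section{Introduction}

In \emph{hypothesis selection} we are given distributions $H_1,\dots,H_n$ on a common domain, together with independent samples from an unknown distribution $P$. The task is to approximate $P$ almost as well as the best hypothesis does. The benchmark is
\[
\OPT=\min_{i\in[n]}\TV(P,H_i),
\]
where $\TV$ is the total variation distance.

\begin{definition}[$(C,\epsilon)$-approximation]
A distribution $Q$ is a $(C,\epsilon)$-approximation if $\TV(Q,P)\le C\cdot\OPT+\epsilon$. An algorithm is \emph{proper} if it always returns one of $H_1,\dots,H_n$.
\end{definition}

The hypotheses have densities $h_1,\dots,h_n$ with respect to a common $\sigma$-finite measure, and nothing is assumed about $P$. We charge unit time for a sample from $P$ or from any $H_i$, for an evaluation $h_i(x)$, and for an elementary operation on real numbers.

If the number of samples may not depend on the domain, then $C\ge2$ is necessary \cite{CDSS}, and $C\ge 3$ is necessary for proper algorithms \cite{BKM}. Standard testing bounds show that $\Omega(\epsilon^{-2}\log(n/\delta))$ samples are needed for failure probability $\delta$, even when $\OPT=0$. Our main theorem attains the best factor and the best number of samples at once, and spends linear time on each sample.

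\begin{theorem}\label{thm:two}
For all $\epsilon,\delta\in(0,1/2)$ there is an algorithm that uses $O(\epsilon^{-2}\log(n/\delta))$ samples from $P$, runs in time
\[
O\left(\frac{n\log(n/\delta)}{\epsilon^2}\right),
\]
and with probability at least $1-\delta$ returns a $(2,\epsilon)$-approximation $Q$.

The density of $Q$ can be evaluated at any point, up to a fixed normalizing constant, within the same time bound. An exact sample from $Q$ takes expected time $O(n/\epsilon^2)$, and $O(n/\epsilon)$ if the algorithm succeeded and $\OPT\le1/2$.
\end{theorem}

The factor $2$ was first achieved by Bousquet, Kane and Moran \cite{BKM}, with $\tilde O(\sqrt n/\epsilon^{2.5})$ samples. Bousquet, Braverman, Efremenko, Kol and Moran \cite{BBEKM} reduced the number of samples to within additional logarithmic factors of the optimum. Aamand, Aliakbarpour, Chen and Silwal \cite{AACS} pointed out that the running time of that algorithm grows polynomially with the size of the domain, and is not finite for continuous distributions. They also ruled out a natural remedy, by showing that an algorithm which outputs a mixture of the hypotheses cannot beat the factor $3-2/n$. To our knowledge, neither the factor $2$ in time $\mathrm{poly}(n,1/\epsilon)$ on general domains, nor the factor $2$ with the optimal number of samples, was known. Our output is not a mixture. It is an average of pointwise weighted quantiles of the densities.

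The same method applies to proper algorithms.

\begin{theorem}\label{thm:three}
For all $\epsilon,\delta\in(0,1/2)$ there is a proper algorithm that uses $O(\epsilon^{-2}\log(n/\delta))$ samples from $P$, runs in time $O(n\epsilon^{-2}\log(n/\delta))$, and with probability at least $1-\delta$ returns a $(3,\epsilon)$-approximation.

If densities cannot be evaluated, and one may only ask whether $h_i(x)<h_j(x)$, then the same holds with running time $O(n\epsilon^{-4}\log(n/\delta))$.
\end{theorem}

The classical minimum distance estimator \cite{Yat,DL} has factor $3$ and can be run in time quadratic in $n$ \cite{MS}. The first nearly linear time algorithms had larger factors \cite{DK,AFJOS}. Aliakbarpour, Bun and Smith \cite{ABS} reached the factor $3$ in time $\tilde O(n/(\delta^3\epsilon^3))$, and the best bound we know of is $\tilde O(n/(\delta\epsilon^2))$ \cite{AACS}. For $\delta=1/n$ these bounds are no better than quadratic, and independent repetition does not help, because choosing among the repetitions is again hypothesis selection and loses a constant factor. Theorem \ref{thm:three} makes the dependence on $1/\delta$ logarithmic.

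The access models differ somewhat. The earlier fast algorithms only compare densities, and some of them are given the masses $H_i(\{h_i<h_j\})$ in place of samples from $H_i$. We always need samples from the hypotheses. With comparisons only, our bound improves on that of \cite{AACS} when $\delta$ is below $\epsilon^2$, up to logarithmic factors.

Finally, the first running time in Theorem \ref{thm:three} is optimal up to a constant when $\delta\le1/n$, and up to a factor $O(\log n)$ for larger $\delta$.

\begin{theorem}\label{thm:lower}
Let $n\ge2$, $C\ge 1$ and $\epsilon,\delta\in(0,1/8]$. A proper algorithm that returns a $(C,\epsilon)$-approximation with probability at least $1-\delta$ on every instance needs, in the worst case, $\Omega(n\epsilon^{-2}\log(1/\delta))$ samples and density evaluations in total. This remains true if all the masses $H_i(\{h_i<h_j\})$ are given for free.
\end{theorem}

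\section{Preliminaries}

Integrals are taken with respect to the common measure. We write $H(g)=\int g\,dH$ and $a_+=\max\{a,0\}$, and we fix $i^*$ with $\TV(P,H_{i^*})=\OPT$. For every measurable $g$ with values in $[0,1]$,
\begin{equation}\label{eq:test}
H_i(g)-P(g)\le\TV(P,H_i).
\end{equation}
If $Q$ has density $f$, then $\TV(Q,H_i)=\int(h_i-f)_+=\frac12\|h_i-f\|_1$.

Let $\Delta_{n+1}$ be the set of probability vectors indexed by $\{0,1,\dots,n\}$. We work with the following convex-concave problem over integrable functions $f\ge0$:
\begin{equation}\label{eq:game}
\min_{f\ge0}\ \max_{\pi\in\Delta_{n+1}}\ \sum_{i=1}^n\pi(i)\left(\int(h_i-f)_+-\TV(P,H_i)\right)+\pi(0)\left(\int f-1\right).
\end{equation}
Denote the inner maximum by $\Val(f)$. The idea of seeking a distribution that is as close as $P$ to every hypothesis, and of studying it by duality, is due to \cite{BKM}; an entropy-based strategy for the dual weights appears in \cite{BBEKM}. In \eqref{eq:game} the function $f$ need not integrate to $1$. This constraint has been handed to the dual player, as the semidefinite constraint is in \cite{GH}. The next claim shows that nothing is lost.

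\begin{claim}\label{clm:reduce}
Let $\alpha>0$ and $\Val(f)\le\alpha$. Let $Z=\alpha+\int f$, and let $Q$ have density $(f+\alpha h_1)/Z$. Then $\TV(Q,H_i)\le\TV(P,H_i)+3\alpha$ for all $i\in[n]$. In particular $Q$ is a $(2,3\alpha)$-approximation.
\end{claim}

\begin{proof}
Taking $\pi$ to be a vertex of the simplex gives $Z\le1+2\alpha$ and $\int(h_i-f)_+\le\TV(P,H_i)+\alpha$. Put $f'=f+\alpha h_1$. Since $f\le f'$,
\[
\TV(Q,H_i)=\int(h_i-f'/Z)_+\le\int(h_i-f)_++\int(f'-f'/Z)_+ .
\]
The last integral equals $(Z-1)_+\le2\alpha$, which proves the first statement. For the second, $\TV(Q,P)\le\TV(Q,H_{i^*})+\OPT\le2\,\OPT+3\alpha$.
\end{proof}

\section{The Algorithm}

We solve \eqref{eq:game} by a repeated game. As in \cite{CHW,GH}, the constraints are weighted by a multiplicative weights (MW) rule, all of them are estimated from the same sampled coordinates, and the estimates are controlled through their second moment. Here a coordinate is a point of the domain.

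The primal player responds to the current weights in closed form. Without the normalization constraint, the minimization over $f$ splits into a separate problem at each point, and the solution is a weighted quantile. Given positive weights $\pi(1),\dots,\pi(n)$ with sum at most $1$ and a \emph{price} $\theta>0$, we define a function $q$ and \emph{tests} $g_1,\dots,g_n$ as follows.
\begin{itemize}
\item If $\sum_{i=1}^n\pi(i)<\theta$, then $q\equiv0$ and $g_i\equiv1$.
\item Otherwise, $q(x)$ is the largest $c\in\{h_1(x),\dots,h_n(x)\}$ such that
\[
\sum_{i:\,h_i(x)\ge c}\pi(i)\ge\theta .
\]
We set $g_i(x)=1$ if $h_i(x)>q(x)$ and $g_i(x)=0$ if $h_i(x)<q(x)$. The indices with $h_i(x)=q(x)$ receive the common value in $(0,1]$ for which $\sum_{i=1}^n\pi(i)g_i(x)=\theta$.
\end{itemize}
We write $(q,g)=\mathrm{Quantile}(\pi,\theta)$. These functions are never tabulated. They are only evaluated at sampled points.

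The dual player faces two difficulties. The distances $\TV(P,H_i)$ cannot be estimated from few samples, and estimating $\int(h_i-q)_+$ from a separate sample of each $H_i$ would take time $n^2$. One cancellation removes both. We have $\int(h_i-q)_+=H_i(g_i)-\int g_iq$, so \eqref{eq:test} gives
\begin{equation}\label{eq:cancel}
\int(h_i-q)_+-\TV(P,H_i)\ \le\ P(g_i)-\int g_iq .
\end{equation}
The right side involves no integral against $H_i$. With the convention $g_0\equiv-1$, the same expression for $i=0$ equals $\int q-1$, the violation of the normalization constraint.

Two points now suffice to estimate all $n+1$ expressions. We draw $x$ from $P$, and $y$ from the mixture with density $m=\sum_{i=1}^n\pi(i)h_i/\sum_{i=1}^n\pi(i)$, and we set
\[
r=\frac{q(y)}{m(y)},\qquad v(i)=g_i(x)-r\,g_i(y).
\]
The importance weight $r$ can be as large as $1/\theta$. We therefore charge the primal player slightly more than the exact price $\pi(0)$, namely $\theta=\pi(0)+4\eta$, where $\eta$ is the step size. This resembles implicit exploration in bandit problems \cite{Neu}. It takes the place of the clipping in \cite{GH}, and it also produces a negative term that pays for the second moment of $v$.

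\begin{algorithm}[H]
\caption{QuantileMW}\label{alg:two}
\begin{algorithmic}[1]
\STATE Input: $\epsilon,\delta$, and access to $P,H_1,\dots,H_n$.
\STATE $\eta\gets\epsilon/21$, \ $T\gets\lceil2\eta^{-2}\ln((n+1)/\delta)\rceil$, \ $w_1(i)\gets1$ for $i=0,\dots,n$.
\FOR{$t=1$ to $T$}
\STATE $\pi_t\gets w_t/\|w_t\|_1$, \ $\theta_t\gets\pi_t(0)+4\eta$.
\STATE $(q_t,g_t)\gets\mathrm{Quantile}(\pi_t,\theta_t)$, \ $g_{t,0}\equiv-1$.
\STATE Draw $x_t\sim P$ and $y_t\sim m_t$, where $m_t\propto\sum_{i=1}^n\pi_t(i)h_i$.
\STATE $r_t\gets q_t(y_t)/m_t(y_t)$.
\FOR{$i=0$ to $n$}
\STATE $v_t(i)\gets g_{t,i}(x_t)-r_t\,g_{t,i}(y_t)$.
\STATE $w_{t+1}(i)\gets w_t(i)\,(1+\eta v_t(i)+2\eta^2v_t(i)^2)$.
\ENDFOR
\ENDFOR
\RETURN $Q$ with density proportional to $7\eta h_1+\frac1T\sum_tq_t$, represented by $\pi_1,\dots,\pi_T$.
\end{algorithmic}
\end{algorithm}

A proper algorithm does not output $q$, so it can drop the normalization constraint. We fix the price at $1/2$, which makes $q_t$ a weighted median. Alongside $v_t$ we form estimates $u_t(i)$ of $\frac12\|q_t-h_i\|_1$, and we return the hypothesis that appears closest to the medians.

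\begin{algorithm}[H]
\caption{MedianMW}\label{alg:three}
\begin{algorithmic}[1]
\STATE Input: $\epsilon,\delta$, and access to $P,H_1,\dots,H_n$.
\STATE $\eta\gets\epsilon/62$, \ $T\gets\lceil\eta^{-2}\ln(4n/\delta)\rceil$, \ $w_1(i)\gets1$ for $i\in[n]$.
\FOR{$t=1$ to $T$}
\STATE $\pi_t\gets w_t/\|w_t\|_1$.
\STATE $(q_t,g_t)\gets\mathrm{Quantile}(\pi_t,1/2)$, \ $s_{t,i}\gets2g_{t,i}-1$.\label{ln:first}
\STATE Draw $x_t\sim P$ and $y_t\sim m_t=\sum_i\pi_t(i)h_i$, and let $r_t\gets q_t(y_t)/m_t(y_t)$.
\STATE $v_t(i)\gets\frac12\big(s_{t,i}(x_t)-r_t\,s_{t,i}(y_t)\big)$ for $i\in[n]$.
\STATE $u_t(i)\gets\frac12(1+r_t)-\min\{q_t(y_t),h_i(y_t)\}/m_t(y_t)$ for $i\in[n]$.\label{ln:last}
\STATE $w_{t+1}(i)\gets w_t(i)\,e^{\eta v_t(i)}$ for $i\in[n]$.
\ENDFOR
\RETURN $H_{\hat\imath}$, where $\hat\imath$ minimizes $\sum_tu_t(i)$.
\end{algorithmic}
\end{algorithm}

\section{Analysis}

Throughout, $\E_t$ denotes expectation conditioned on everything before iteration $t$. We begin with the pointwise properties of the primal response.

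\begin{lemma}\label{lem:quantile}
Let $(q,g)=\mathrm{Quantile}(\pi,\theta)$, and let $m$ be the mixture defined above. At every point of the domain:
\begin{enumerate}
\item[(i)] $g_i\in[0,1]$ and $g_i\cdot(h_i-q)=(h_i-q)_+$ for all $i\in[n]$.
\item[(ii)] $\sum_{i=1}^n\pi(i)g_i\le\theta$. Equality holds if $\sum_{i=1}^n\pi(i)\ge\theta$, and in particular wherever $q>0$.
\item[(iii)] $0\le\theta q\le m$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three statements are immediate when $\sum_{i=1}^n\pi(i)<\theta$. Otherwise, the maximality of $q(x)$ gives
\[
\sum_{i:\,h_i(x)>q(x)}\pi(i)<\theta\le\sum_{i:\,h_i(x)\ge q(x)}\pi(i).
\]
So the value assigned to ties is well defined, and (i) and (ii) hold by construction. Since $g_i>0$ only where $h_i\ge q$, we have $\theta q=\sum_{i=1}^n\pi(i)g_iq\le\sum_{i=1}^n\pi(i)h_i\le m$.
\end{proof}

By (iii), $q$ vanishes wherever $m$ does. Hence for $y\sim m$ and bounded $\phi$,
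\begin{equation}\label{eq:importance}
\E\left[\frac{q(y)}{m(y)}\,\phi(y)\right]=\int\phi\,q .
\end{equation}

The next lemma is the heart of the argument. The total weight in Algorithm \ref{alg:two} grows slowly for every outcome of the samples, however large $r_t$ is.

\begin{lemma}\label{lem:potential}
In Algorithm \ref{alg:two}, $\|w_{t+1}\|_1\le(1+6\eta^2)\|w_t\|_1$ for every $t$.
\end{lemma}

\begin{proof}
The weights stay positive because $1+z+2z^2>0$ for all $z$. We drop the index $t$. Let $G=\sum_{i=0}^n\pi(i)g_i$. By Lemma \ref{lem:quantile}(ii), $G\le\theta-\pi(0)=4\eta$ everywhere, and $G(y)=4\eta$ if $r>0$. Thus
\[
\sum_{i=0}^n\pi(i)v(i)=G(x)-rG(y)\le4\eta(1-r).
\]
For every $i$, including $i=0$, we have $g_i(x)g_i(y)\ge0$, and so $v(i)^2\le1+r^2|g_i(y)|$. Moreover $\sum_{i=0}^n\pi(i)|g_i(y)|\le\pi(0)+\theta\le2\theta$, and $\theta r\le1$ by Lemma \ref{lem:quantile}(iii). Thus
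\[
\sum_{i=0}^n\pi(i)v(i)^2\le1+2\theta r^2\le1+2r .
\]
Combining the two bounds,
\[
\frac{\|w_{t+1}\|_1}{\|w_t\|_1}\le1+4\eta^2(1-r)+2\eta^2(1+2r)=1+6\eta^2 .\qedhere
\]
\end{proof}

The estimate for an individual constraint may have variance of order $1/\eta$, which is too large for a Bernstein-type bound. We compare its expectation directly with the weight instead. The following lemma is proved in Appendix \ref{app:conc}.

\begin{lemma}\label{lem:weights}
In Algorithm \ref{alg:two}, with probability at least $1-\delta$, for all $i\in\{0,\dots,n\}$,
\[
\eta\sum_{t=1}^T\E_tv_t(i)\le\ln w_{T+1}(i)+\ln\frac{n+1}{\delta}.
\]
\end{lemma}

These lemmas give the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:two}]
By Lemma \ref{lem:potential}, $\ln w_{T+1}(i)\le\ln(n+1)+6\eta^2T$ for all $i$. On the event of Lemma \ref{lem:weights}, the choice of $T$ therefore gives
\begin{equation}\label{eq:avg}
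\frac1T\sum_{t=1}^T\E_tv_t(i)\le6\eta+\frac{2\ln((n+1)/\delta)}{\eta T}\le7\eta\qquad(i=0,\dots,n).
\end{equation}
By \eqref{eq:importance}, $\E_tv_t(i)=P(g_{t,i})-\int g_{t,i}q_t$. Let $f=\frac1T\sum_tq_t$. For $i=0$, inequality \eqref{eq:avg} reads $\int f-1\le7\eta$. For $i\in[n]$, convexity and \eqref{eq:cancel}, which is valid by Lemma \ref{lem:quantile}(i), give
\begin{align*}
\int(h_i-f)_+-\TV(P,H_i)&\le\frac1T\sum_{t=1}^T\left(\int(h_i-q_t)_+-\TV(P,H_i)\right)\\
&\le\frac1T\sum_{t=1}^T\E_tv_t(i)\le7\eta .
\end{align*}
Hence $\Val(f)\le\alpha$ for $\alpha=7\eta=\epsilon/3$. By Claim \ref{clm:reduce}, $Q$ is a $(2,\epsilon)$-approximation.

We turn to the resources. Each of the $T=O(\epsilon^{-2}\log(n/\delta))$ iterations draws one sample from $P$ and one from a hypothesis, and evaluates the $n$ densities at these two points. A weighted quantile of $n$ numbers takes $O(n)$ time, by repeatedly finding the unweighted median \cite{BFPRT} and discarding half of the numbers. So an iteration takes $O(n)$ time. Evaluating $f+\alpha h_1$ at a point requires $T$ such quantiles.

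To sample from $Q$, repeat the following trial until it accepts. With probability $1/2$, choose $t\in[T]$ uniformly, draw $y\sim m_t$, and accept with probability $4\eta q_t(y)/m_t(y)$. This is at most $1$ because $\theta_t\ge4\eta$. Otherwise, draw $y\sim H_1$ and accept with probability $4\eta\alpha$. A trial takes $O(n)$ time, and the accepted points have sub-probability density $2\eta(f+\alpha h_1)$. So the output has law $Q$, and the expected number of trials is $1/(2\eta Z)$, where $Z=\alpha+\int f$. We always have $Z\ge\alpha$. If $\Val(f)\le\alpha$ and $\OPT\le1/2$, then $1-\int f\le\int(h_{i^*}-f)_+\le1/2+\alpha$, so $Z\ge1/2$.
\end{proof}

For the proper algorithm we isolate what is required of one iteration, because it will be implemented in two ways.

\begin{lemma}\label{lem:select}
Suppose that lines \ref{ln:first}--\ref{ln:last} of Algorithm \ref{alg:three} are replaced by any procedure that defines an integrable, possibly random, function $q_t$ and vectors $v_t,u_t$. Put $d_t(i)=\frac12\E_t\|q_t-h_i\|_1$, and assume that for all $t$ and $i$:
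\begin{enumerate}
\item[(a)] $\E_tv_t(i)\ge d_t(i)-\TV(P,H_i)$;
\item[(b)] $\sum_j\pi_t(j)\E_tv_t(j)\le7\eta$;
\item[(c)] $\E_tu_t(i)=d_t(i)$;
\item[(d)] $\E_te^{|v_t(i)|}\le7$ and $\E_te^{|u_t(i)|}\le7$.
\end{enumerate}
Then $H_{\hat\imath}$ is a $(3,\epsilon)$-approximation with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
Let $\ell=\ln(4n/\delta)\le\eta^2T$ and $D(i)=\frac1T\sum_td_t(i)$. By (b), (d) and the first part of Lemma \ref{lem:subexp}, $\E_t\|w_{t+1}\|_1\le(1+14\eta^2)\|w_t\|_1$. By Markov's inequality, with probability at least $1-\delta/4$,
\[
\eta\sum_tv_t(i^*)\le\ln\|w_{T+1}\|_1\le14\eta^2T+\ell\le15\eta^2T .
\]
Apply the second part of Lemma \ref{lem:subexp} to the sequence $-v_t(i^*)$ and to the $2n$ sequences $\pm u_t(i)$. Except with probability $(2n+1)e^{-\ell}\le3\delta/4$, each of these sums exceeds the sum of its conditional expectations by at most $8\eta T$. On the intersection of the two events, (a) gives $D(i^*)\le\OPT+23\eta$, and (c) gives $D(\hat\imath)\le D(i^*)+16\eta$.

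The triangle inequality through $q_t$ shows that $\TV(H_i,H_j)\le D(i)+D(j)$ for all $i,j$. Hence
\[
\TV(P,H_{\hat\imath})\le\OPT+D(i^*)+D(\hat\imath)\le3\,\OPT+62\eta=3\,\OPT+\epsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
We check (a)--(d) for Algorithm \ref{alg:three} as written, again dropping $t$. By Lemma \ref{lem:quantile}, we have $s_i\in[-1,1]$, $s_i\cdot(h_i-q)=|h_i-q|$, $\sum_i\pi(i)s_i\equiv0$ and $r\in[0,2]$. Applying \eqref{eq:test} to $(1+s_i)/2$ gives
\begin{equation}\label{eq:sign}
\tfrac12\|q-h_i\|_1=\tfrac12\left(H_i(s_i)-\int s_iq\right)\le\TV(P,H_i)+\tfrac12\left(P(s_i)-\int s_iq\right).
\end{equation}
By \eqref{eq:importance} the last term is $\E v(i)$, which proves (a). Condition (b) holds because $\sum_i\pi(i)v(i)=0$. For (c),
\[
\E u(i)=\tfrac12\left(1+\int q\right)-\int\min\{q,h_i\}=\tfrac12\|q-h_i\|_1 .
\]
Finally $|v(i)|,|u(i)|\le3/2$, which gives (d). An iteration takes one sample from $P$ and $O(n)$ time, so the first statement follows from Lemma \ref{lem:select}. The implementation with comparisons is given in Appendix \ref{app:compare}.
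\end{proof}

\section{Lower Bound}

This section proves Theorem \ref{thm:lower}. One hypothesis is uniform, and the others are small random perturbations of it. Before an algorithm can return the uniform hypothesis it must rule out each perturbation separately, and one evaluation carries only $O(\epsilon^2)$ information about one of them. The change of measure is the one familiar from best arm identification \cite{MT}.

Fix an algorithm that meets the guarantee using at most $K$ samples and evaluations. Let $a=4\epsilon\le1/2$, and let the domain be $[N]$, where $N\ge2K^2/\delta$ is a multiple of $2^{n-1}$. Choose $\sigma:[N]\to\{-1,1\}^{n-1}$ uniformly among the maps that take every value equally often. Define
\[
h_i(x)=\frac{1+a\sigma_i(x)}{N}\quad(i<n),\qquad h_n(x)=\frac1N .
\]
The masses $H_i(\{h_i<h_j\})$ do not depend on $\sigma$, so they carry no information. In \emph{instance $j$} we take $P=H_j$. Then $\OPT=0$, while $\TV(H_j,H_n)=2\epsilon$ for $j<n$. So the algorithm returns $H_n$ with probability at least $1-\delta$ in instance $n$, and with probability at most $\delta$ in every other instance.

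Call a point \emph{touched} if it has been sampled or queried. In the \emph{ideal} version of an instance, every sample is a uniformly random untouched point. When a point is first touched it receives independent signs. These are unbiased, except that $\sigma_i(x)$ has mean $a$ if $x$ was sampled from $H_i$ with $i<n$. The proof has two steps, and the first passes to this ideal version.

\begin{lemma}\label{lem:ideal}
In each instance, the transcripts of the algorithm in the real and ideal versions are within total variation distance $\delta$.
\end{lemma}

\begin{proof}
Condition on the history, including the full sign vectors of all touched points. The likelihood of the history depends on $\sigma$ only through these vectors, so $\sigma$ is uniform among the balanced maps that agree with them.

If the algorithm queries an untouched point, its sign vector is drawn without replacement from a balanced population of size $N$ with at most $K$ members removed. This is within distance $K/N$ of uniform.

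If the algorithm draws a sample, its sign vector has exactly the ideal law. The sample is a touched point with probability at most $2K/N$. Conditioned on being untouched, it is by symmetry a uniform untouched point, independent of its sign vector. So this step is within distance $2K/N$ of the ideal one.

Coupling the $K$ steps one at a time gives total distance at most $2K^2/N\le\delta$.
\end{proof}

\begin{lemma}\label{lem:kl}
Let $K_j$ be the number of evaluations of $h_j$. In ideal instance $n$, $\E K_j\ge\ln(1/\delta)/(64\epsilon^2)$ for every $j<n$.
\end{lemma}

\begin{proof}
Write $\kl$ for the relative entropy between Bernoulli distributions. In ideal instances $n$ and $j$, the conditional law of the next answer given the transcript is the same, except when $h_j$ is evaluated for the first time at a point sampled from $P$. Such a step contributes
\[
\kl\left(\tfrac12,\tfrac{1+a}2\right)=-\tfrac12\ln(1-a^2)\le a^2 .
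\]
By the chain rule, the relative entropy of the transcript in instance $n$ from that in instance $j$ is at most $a^2\E K_j$. By Lemma \ref{lem:ideal}, the probability of returning $H_n$ is at least $1-2\delta$ in the former and at most $2\delta$ in the latter. The data processing inequality and $\delta\le1/8$ now give
\[
16\epsilon^2\,\E K_j\ge\kl(1-2\delta,2\delta)=(1-4\delta)\ln\frac{1-2\delta}{2\delta}\ge\frac12\ln\frac3{8\delta}\ge\frac14\ln\frac1\delta .\qedhere
\]
\end{proof}

Summing over $j<n$ gives $K\ge(n-1)\ln(1/\delta)/(64\epsilon^2)$, which proves Theorem \ref{thm:lower}.

\appendix

\section{Martingale lemmas}\label{app:conc}

Both lemmas below are instances of the standard exponential supermartingale argument. The first is in the spirit of the second-order analyses of MW in \cite{CMS,CHW}.

\begin{lemma}\label{lem:product}
Let $\eta>0$, and let $Y_1,\dots,Y_T$ be adapted, bounded random variables with $\eta Y_t\le1/2$. For every $\ell>0$, with probability at least $1-e^{-\ell}$,
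\[
\eta\sum_t\E_tY_t\le\ell+\sum_t\ln(1+\eta Y_t+2\eta^2Y_t^2).
\]
\end{lemma}

\begin{proof}
Let $M_t=\prod_{\tau\le t}(1-\eta Y_\tau)\exp(\eta\E_\tau Y_\tau)$. Since $(1-z)e^z\le1$, this is a positive supermartingale with $M_0=1$. Hence $M_T\le e^\ell$ with probability at least $1-e^{-\ell}$. For $z\le1/2$,
\[
(1-z)(1+z+2z^2)=1+z^2(1-2z)\ge1 ,
\]
so $-\ln(1-\eta Y_t)\le\ln(1+\eta Y_t+2\eta^2Y_t^2)$. Taking the logarithm of $M_T\le e^\ell$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weights}]
We have $0\le r_t\le1/\theta_t\le1/(4\eta)$. So the estimates are bounded, $v_t(i)\le1$ for $i\in[n]$, and $v_t(0)=r_t-1\le1/(4\eta)$. In all cases $\eta v_t(i)\le1/2$. Apply Lemma \ref{lem:product} to $Y_t=v_t(i)$ with $\ell=\ln((n+1)/\delta)$. The sum of logarithms is exactly $\ln w_{T+1}(i)$. A union bound over the $n+1$ indices finishes the proof.
\end{proof}

\begin{lemma}\label{lem:subexp}
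Let $0<\eta\le1$, and let $Y_1,\dots,Y_T$ be adapted with $\E_te^{|Y_t|}\le B$. Then
\[
\E_te^{\eta Y_t}\le1+\eta\E_tY_t+B\eta^2 .
\]
Moreover, for every $\ell>0$, with probability at least $1-e^{-\ell}$,
\[
\sum_t(Y_t-\E_tY_t)\le B\eta T+\ell/\eta .
\]
\end{lemma}

\begin{proof}
The power series of the exponential gives $e^{\eta Y}\le1+\eta Y+\eta^2e^{|Y|}$, which proves the first part. It follows that $\exp\big(\sum_{\tau\le t}(\eta Y_\tau-\eta\E_\tau Y_\tau-B\eta^2)\big)$ is a supermartingale. Markov's inequality proves the second part.
\end{proof}

\section{Selection with comparisons only}\label{app:compare}

We prove the second statement of Theorem \ref{thm:three}. Let $k=2\kappa+1$ be the smallest odd integer that is at least $\eta^{-2}$. If $n<k$, we use the quadratic time minimum distance estimator \cite{MS}, with the masses of the sets $\{h_i<h_j\}$ estimated by sampling. It returns a $(3,\epsilon)$-approximation with probability $1-\delta$ from $O(\epsilon^{-2}\log(n/\delta))$ samples of each distribution, in time $O(n^2\epsilon^{-2}\log(n/\delta))$. This is within the claimed bound, so assume $n\ge k$.

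We replace the weighted median by the median of $k$ sampled hypotheses. In an iteration with weights $\pi$, draw indices $j_1,\dots,j_k\sim\pi$ and uniform tags $U_1,\dots,U_k\in[0,1]$, all independently. At a point $x$, order the pairs $(h_{j_l}(x),U_l)$ lexicographically, and let $L(x)\in[k]$ be the index of the median pair. Define
\[
q(x)=h_{j_{L(x)}}(x),\qquad
s_i(x)=\begin{cases}1&\text{if }h_i(x)>q(x),\\ 1-2U_{L(x)}&\text{if }h_i(x)=q(x),\\ -1&\text{if }h_i(x)<q(x).\end{cases}
\]
Both $L(x)$ and $s_i(x)$ are determined by comparisons. At least half of the $k$ values are at least the median, so
\begin{equation}\label{eq:dominate}
q\le\frac2k\sum_{l=1}^kh_{j_l},\qquad\int q\le2 .
\end{equation}
Now draw $x\sim P$, $y_l\sim H_{j_l}$ for $l\in[k]$, and $z_i\sim H_i$ for $i\in[n]$, all independently. Let $A=\{l:L(y_l)=l\}$, and set
\[
S_i=\sum_{l\in A}s_i(y_l),\qquad v(i)=\tfrac12\big(s_i(x)-S_i\big),\qquad u(i)=\tfrac12\big(s_i(z_i)-S_i\big).
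\]
This takes one sample from $P$, and $1+k+n$ median computations of cost $O(k)$ each. The sums $S_i$ cost $O(nk)$. So an iteration takes $O(nk)=O(n/\epsilon^2)$ time, and it remains to verify the conditions of Lemma \ref{lem:select}.

\begin{lemma}
These estimates satisfy conditions (a)--(d).
\end{lemma}

\begin{proof}
First condition on the indices and tags. Then
\[
\E S_i=\sum_{l=1}^k\int\mathbf 1\{L=l\}\,h_{j_l}\,s_i=\int s_iq .
\]
As before, $s_i\in[-1,1]$ and $s_i\cdot(h_i-q)=|h_i-q|$, so \eqref{eq:sign} holds. After averaging over the indices and tags, it gives (a) and (c). The size $|A|$ is a sum of independent Bernoulli variables with total mean $\int q\le2$. Since $|v(i)|,|u(i)|\le(1+|A|)/2$, both exponential moments in (d) are at most $e^{1/2}\exp(2(\sqrt e-1))<7$.

For (b), let $G=\sum_i\pi(i)s_i$, fix a point $z$, and put
\[
R_l=\pi\{i:h_i(z)<h_{j_l}(z)\}+U_l\cdot\pi\{i:h_i(z)=h_{j_l}(z)\}.
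\]
The $R_l$ are independent and uniform on $[0,1]$, and almost surely they are ordered in the same way as the pairs $(h_{j_l}(z),U_l)$. By the definition of $s_i$, we have $G(z)=1-2R_{L(z)}$, and $R_{L(z)}$ is the median of $R_1,\dots,R_k$.

This median lies between the $\kappa$-th and $(\kappa+1)$-th order statistics of $R_2,\dots,R_k$, which are independent of $j_1$. Each of these two order statistics has mean within $1/(2k)$ of $1/2$ and variance at most $1/(4k)$. So its expected distance from $1/2$ is at most $1/\sqrt k\le\eta$. Therefore
\[
\E\big[\,|G(z)|\ \big|\ j_1\big]\le4\eta\qquad\text{for every }z .
\]
It follows that $\E P(|G|)\le4\eta$. By \eqref{eq:dominate} and the symmetry among the $k$ draws, it also follows that $\E\int|G|\,q\le2\,\E\int|G|\,h_{j_1}\le8\eta$. Hence
\[
\sum_i\pi(i)\E v(i)=\tfrac12\E\left[P(G)-\int Gq\right]\le6\eta .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

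\bibitem{CDSS} S.-O. Chan, I. Diakonikolas, R. Servedio and X. Sun. Near-optimal density estimation in near-linear time using variable-width histograms. \emph{NIPS}, 2014.

\bibitem{BKM} O. Bousquet, D. Kane and S. Moran. The optimal approximation factor in density estimation. \emph{COLT}, 2019.

\bibitem{BBEKM} O. Bousquet, M. Braverman, K. Efremenko, G. Kol and S. Moran. Statistically near-optimal hypothesis selection. \emph{FOCS}, 2021.

\bibitem{AACS} A. Aamand, M. Aliakbarpour, J. Y. Chen and S. Silwal. How fast can you find a good hypothesis? arXiv preprint, 2025.

\bibitem{Yat} Y. Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \emph{Annals of Statistics}, 13(2), 1985.

\bibitem{DL} L. Devroye and G. Lugosi. \emph{Combinatorial Methods in Density Estimation}. Springer, 2001.

\bibitem{MS} S. Mahalanabis and D. \v{S}tefankovi\v{c}. Density estimation in linear time. \emph{COLT}, 2008.

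\bibitem{DK} C. Daskalakis and G. Kamath. Faster and sample near-optimal algorithms for proper learning mixtures of Gaussians. \emph{COLT}, 2014.

\bibitem{AFJOS} J. Acharya, M. Falahatgar, A. Jafarpour, A. Orlitsky and A. T. Suresh. Maximum selection and sorting with adversarial comparators. \emph{Journal of Machine Learning Research}, 19, 2018.

\bibitem{ABS} M. Aliakbarpour, M. Bun and A. Smith. Optimal hypothesis selection in (almost) linear time. \emph{NeurIPS}, 2024.

\bibitem{GH} D. Garber and E. Hazan. Almost optimal sublinear time algorithm for semidefinite programming. arXiv preprint, 2012.

\bibitem{CHW} K. Clarkson, E. Hazan and D. Woodruff. Sublinear optimization for machine learning. \emph{Journal of the ACM}, 59(5), 2012.

\bibitem{Neu} G. Neu. Explore no more: improved high-probability regret bounds for non-stochastic bandits. \emph{NIPS}, 2015.

\bibitem{BFPRT} M. Blum, R. Floyd, V. Pratt, R. Rivest and R. Tarjan. Time bounds for selection. \emph{Journal of Computer and System Sciences}, 7(4), 1973.

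\bibitem{MT} S. Mannor and J. Tsitsiklis. The sample complexity of exploration in the multi-armed bandit problem. \emph{Journal of Machine Learning Research}, 5, 2004.

\bibitem{CMS} N. Cesa-Bianchi, Y. Mansour and G. Stoltz. Improved second-order bounds for prediction with expert advice. \emph{Machine Learning}, 66, 2007.

\end{thebibliography}

\end{document}
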